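# Just-likely intersections of curves and divisors in Hilbert modular surfaces and Siegel modular varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. The just-likely intersection conjecture [AHS, Conjecture 1] concerns generically ordinary subvarieties $C,D$ of complementary dimension in a mod $p$ Shimura variety. It predicts that the pairs $(x,y)$ with $A_x$ isogenous to $A_y$ are Zariski dense in $C\times D$.

**Previous results.** To my knowledge, the following cases were known.

- Products of modular curves were treated by Chai–Oort [CO1] and Asvin G. [As].
- When $D$ is a point, the conjecture is the density of ordinary Hecke orbits, due to Chai [C2] and van Hoften [vH].
- Curves meeting *special* divisors in orthogonal Shimura varieties were treated by Maulik–Shankar–Tang [MST] and Tayou [Ta], with recent extensions by Jiang–Shankar–Yang [JSY] and Jiang–Shankar [JS].
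- Asvin G., He and Shankar [AHS] treat two curves in a Hilbert modular surface. They assume that $p$ splits, that both curves are proper, and that one is ample.

We remove all three hypotheses of [AHS]. We also prove the conjecture for a curve and an arbitrary divisor in $\mathcal A_g$, for odd $p$. Subvarieties below are irreducible and locally closed.

**Theorem A.** *Let $F$ be a real quadratic field and $p$ any prime: split, inert or ramified. Let $C,D$ be generically ordinary curves in a Hilbert modular surface for $\mathcal O_F$ over $k$. Then the pairs $(x,y)$ admitting an $\mathcal O_F$-linear isogeny $A_x\to A_y$ are Zariski dense in $C\times D$.*

**Theorem B.** *Let $p$ be odd and $g\ge2$. Let $C$ be a curve and $D$ a divisor in $\mathcal A_{g,k}$, both generically ordinary. Then the pairs $(x,y)$ admitting an isogeny $A_x\to A_y$ that respects the polarizations up to a scalar are Zariski dense in $C\times D$.*

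The following application was predicted in [AHS, §1].

**Corollary C.** *Let $A$ be an ordinary abelian fourfold over a global function field of odd characteristic, not geometrically isogenous to a constant one. Then at infinitely many places, the reduction of $A$ is geometrically isogenous to the Jacobian of a smooth curve.*

Indeed, over a finite extension $A$ is isogenous to a principally polarized fourfold, which defines a curve in $\mathcal A_4$. The open Torelli locus is a generically ordinary divisor.

As in the conjecture of [AHS], isogenies of any degree are allowed. We do not claim the prime-to-$p$ variant stated in [JSY], or the case where both subvarieties have dimension greater than one.

**Method.** We do not compare local and global intersection numbers. If $f$ is an equation for $D$ and a curve avoids $D$, then $df/f$ has few poles on that curve, as in the Mason–Stothers $abc$ theorem. We apply this to many Hecke translates of $f$ at once and obtain a height bound.

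For Theorem A, the bound is made impossibly strong using endomorphisms of one ordinary point, an instance of Chai's local stabilizer principle. For Theorem B, we construct $p$-isogenous curves that violate it. These replace the partial Frobenius twists of [CO1, AHS].

## 2. Preliminaries

In each setting, "isogenous" has the meaning given in the corresponding theorem. Write $O=\mathcal O_F$ and $O_p=O\otimes\mathbb Z_p$. For $A$ over a field $K$, put $T(A)=\varprojlim A[p^n](\bar K)$.

Fix a level $N\ge3$ prime to $p$. Let $S$ be the ordinary locus in a connected component of the moduli space of level $N$. Let $X\to S$ be the finite étale Igusa cover, which parametrizes bases of $T(A)/p$ (over $O/p$ in the Hilbert case).

Call a prime-to-$p$ quasi-isogeny *admissible* if it respects these bases and the $O$-action, if any, and multiplies the polarization by a scalar $\equiv1 \bmod p$. We use four standard facts.

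**(F1)** $X$ is smooth and irreducible ([FC, V.7], [DR, §4]).

**(F2)** Let $X^*$ be the normalization of the minimal compactification in $X$. The Hodge line bundle $\omega$ is ample on $X^*$, and the Hasse invariant $\mathrm{Ha}$ is a section of $\omega^{p-1}$. Prime-to-$p$ isogenies identify Hodge bundles and Hasse invariants, including at the boundary ([FC, V.2], [C1], [DP]).

**(F3)** By Serre–Tate theory [Ka], each completion $\widehat X_x$ is a formal torus. Its coordinates $q(e,e')$ are bilinear in $e\in T(A_x)$ and $e'\in T(A_x^\vee)$, and are functorial for homomorphisms. The forms $d\log q$ come from global forms through the Kodaira–Spencer map. They give a trivialization of the tangent bundle,
$$\theta\in\mathfrak t\otimes H^0(X,\Omega^1),$$
which admissible quasi-isogenies preserve. In the Siegel case, $\mathfrak t$ is the space of symmetric bilinear forms on $k^g$. In the Hilbert case, $\widehat X_x\cong O_p\otimes\widehat{\mathbb G}_m$ and $\mathfrak t=O\otimes k$.

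**(F4)** The orbit of a point of $X(k)$ under admissible quasi-isogenies is dense. In the Siegel case, polarization-preserving $\ell$-power quasi-isogenies suffice, for any one prime $\ell\nmid pN$. This is Chai's theorem ([C2], [CO2, §9]), transferred from $S$ to $X$ by (F1).

A *curve in $X$* is a smooth connected curve $Y$ with a nonconstant map $j:Y\to X$. It is *separable* if $j^*\theta\ne0$. Let $\bar Y$ be its smooth completion and $\partial Y=\bar Y\setminus Y$. Put
$$h(Y)=\deg_{\bar Y} j^*\omega=\frac{\deg\operatorname{div}(j^*\mathrm{Ha})}{p-1}>0,\qquad \chi(Y)=\deg\Omega^1_{\bar Y}(\partial Y).$$

The pullbacks of the forms $d\log q$ are fixed by the Cartier operator, as one checks in a completed local ring. So they are logarithmic derivatives of rational functions, and
$$j^*\theta\in\mathfrak t\otimes H^0(\bar Y,\Omega^1(\partial Y)).\tag{1}$$

A *translate* of $Y$ is a curve $j':Y'\to X$ with a finite étale map $\rho:Y'\to Y$ and an admissible quasi-isogeny $\rho^*j^*A\to j'^*A$. We require $\rho$ to be dominated by the splitting cover of $j^*A[n]$ for some $n$ prime to $p$. The level structure forces semistable reduction, so $\rho$ is tame at $\partial Y$. Hence
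$$h(Y')=\deg\rho\cdot h(Y),\qquad \chi(Y')=\deg\rho\cdot\chi(Y),\qquad j'^*\theta=\rho^*j^*\theta.\tag{2}$$

**Lemma 2.1.** *If the isogenous pairs are not dense in $C\times D$, then after shrinking $C$ and $D$ there are none.*

*Proof.* Embed $C$ and $D$ in projective spaces over a finite field of definition. The closure $Z$ of the isogenous pairs is stable under $\mathrm{Frob}\times1$. Its fibres $Z_y\subset C$ are therefore Frobenius-stable, and they are cut out by forms of one fixed degree. The space of forms of that degree vanishing on $Z_y$ is defined over the finite field, so only finitely many sets $Z_y$ occur.

Thus $Z$ is a finite union of products $C_i\times D_i$ of closed sets. In each product one factor is a proper subset. Remove those factors. ∎

**Lemma 2.2.** *Let $K_0\subset K$ be algebraically closed fields of characteristic $p$. If a polarized ordinary abelian variety over $K$ is isogenous to an abelian variety over $K_0$, then it is defined over $K_0$.*

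*Proof.* A finite subgroup scheme of an ordinary abelian variety over $K$ is a product of a constant group and a diagonalizable group. So the kernel of the isogeny descends to $K_0$. Homomorphisms of abelian varieties descend too. ∎

## 3. Proof of Theorem A

By Lemma 2.1, it suffices to derive a contradiction from the assumption that no point of $C$ is isogenous to a point of $D$. This assumption persists if we shrink a curve, or replace its family by an isogenous family over a finite cover.

### 3.1. Good position

**Lemma 3.1.** *After such replacements, $C$ and $D$ are smooth locally closed curves in $X$. Moreover, there are $c\in C$ and $y\in D$ whose tangent lines in $\mathfrak t$ are distinct, with that of $D$ not $O$-stable.*

*Proof.* Prime-to-$p$ isogenies change the class of the polarization module arbitrarily. So any family can be moved into $X$. At a point of a curve, the Serre–Tate parameter is an element $q\in O_p\otimes_{\mathbb Z_p} U$, where $U=1+tk[[t]]$. Prime-to-$p$ isogenies multiply $q$ by units.

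The map $d\log$ is injective on $U/p$. The generic tangent vector is $d\log q/dt\in O\otimes k((t))$. When nonzero, it spans an $O$-stable line exactly when it is not a unit.

*Suppose $p$ is inert.* The Cartier operator exchanges the two components of $\theta$ under $O\otimes k=k^2$. So the generic tangent vector of an embedded curve is a unit. Changing the Igusa structure on $C$ by $a\in\mathbb F_{p^2}^\times$ multiplies its tangent vectors by $a^2$. There is an $a$ with $a^2\notin\mathbb F_p$, so we can make the two lines distinct.

*Suppose $p$ is not inert.* We first show that each $\mathfrak p$-component of $q$ is nontrivial. This is clear if $p$ ramifies. If $p$ splits, we argue as in [AHS, Theorem 2.4].

A trivial component would split the connected–étale sequence of $A[\mathfrak p^\infty]$ over $k((t))$. Such splittings are unique over reduced rings, and $k((t))$ is separable over a global field of definition. So the splitting descends to that field. By de Jong's theorem $\operatorname{End}(A)\otimes\mathbb Z_p=\operatorname{End}(A[p^\infty])$ [dJ, Theorem 2.6], we get $\operatorname{End}^0_F(A)\neq F$. Thus $A$ has complex multiplication, and by Grothendieck's theorem it is isogenous to a constant variety. Lemma 2.2 makes the family constant, a contradiction.

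Quotienting by $A[\mathfrak p]^0$ multiplies $q$ by a generator of $\mathfrak pO_p$. If $q$ is divisible by $p$, the moduli map has zero differential, so $A=A_1^{(p)}$ for a family $A_1$ with parameter $q/p$.

With these two operations we can arrange, for both curves, that $q$ is divisible by no $\mathfrak p\mid p$. Since $O/\mathfrak p=\mathbb F_p$, the generic tangent vectors are then units. Quotient once more for $C$, so that its tangent vector is a nonzero nonunit. General points $c,y$ now work. ∎

The variety $X^*\setminus\{\mathrm{Ha}=0\}$ is affine. Choose regular functions $f,b$ on it such that $f$ is a local equation of $D$ at $y$, $b(y)\neq0$, and $b$ vanishes on $\{f=0\}\setminus D$. Choose $e$ so that $b\,\mathrm{Ha}^e$ is regular on $X^*$.

Using $\theta$, regard $w=b\,df/f$ as a rational map $X\dashrightarrow\mathfrak t^\vee$. Write $\theta|_C=\xi\tau$, where $\tau$ is a rational one-form generating $\Omega^1_C$ at $c$ and $\xi:C\dashrightarrow\mathfrak t$. These data are now fixed.

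### 3.2. Highly tangent Hecke translates

Let $\zeta\in\mathfrak t$ span the tangent line of $D$ at $y$, and choose $\alpha\in O$ with $\alpha\zeta\notin k\zeta$. Let $m$ be a large integer with $\zeta\in O\otimes\mathbb F_{p^m}$, and put $\mu=p^m$.

The ring $R=\operatorname{End}_O(A_y)$ is an order in a CM quadratic extension $E/F$. By Tate's theorem, $R\otimes\mathbb Z_p=O_p\times O_p$, the factors acting on $T(A_y)$ and $T(A_y^\vee)$. Let $n_0=[\mathcal O_E:R]$, which is prime to $p$. Consider $\gamma\in R$ with
$$\gamma\equiv1\bmod Nn_0\mathcal O_E,\qquad \gamma\equiv(1,1+p^m\alpha)\bmod p^{m+1}.\tag{3}$$
Such a $\gamma$ is admissible and preserves the level structure. It acts on $\widehat X_y$ by an element $1+p^m\alpha'$ with $\alpha'\equiv\alpha \bmod p$.

Parametrize $D$ at $y$ by $\delta(t)$, with tangent vector $\zeta$. In the formal torus, $\gamma\delta=\delta\cdot(\alpha'\delta)^{\mu}$. Therefore
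$$f(\gamma\delta(t))=df_y(\alpha\zeta)\,t^{\mu}+O(t^{\mu+1}),\qquad df_y(\alpha\zeta)\ne0.\tag{4}$$

By Dirichlet's theorem for ray classes, there are $\gamma_1,\dots,\gamma_r$ satisfying (3) that generate degree-one primes of $E$ over distinct unramified rational primes $\ell_i$, with
$$1\le s:=\sum_i\frac1{\ell_i-1}\le2.$$
Put $\nu_i=\gamma_i\bar\gamma_i$. Let $X'\to X$ be the connected splitting cover of $A[\nu_1\cdots\nu_r]$, and let $d$ be its degree.

Let $\Gamma$ be the set of subgroups $H=\bigoplus H_i$ over $X'$, where $H_i\subset A[\nu_i]$ is zero or a line. Then $|\Gamma|=\prod(\ell_i+2)$. Each admissible quotient $A\to A/H$ defines an étale map $\pi_H:X'\to X$.

**Lemma 3.2.** *At least $3^{-6}d|\Gamma|$ points $P\in X'$ have the following property. There are $H,H'\in\Gamma$ and an index $i$ such that $\pi_H(P)=\pi_{H'}(P)=y$, and $\pi_{H'}=\gamma_i\circ\pi_H$ on the completion at $P$.*

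*Proof.* Exactly two lines in $A_y[\nu_j]$ are $R$-stable. Choose $i$, and for each $j\ne i$ choose a line $G_j\subset A_y[\nu_j]$ that is not $R$-stable. Let $z\in X$ be the point $A_y/\bigoplus G_j$. The number of choices is $s\prod(\ell_j-1)\ge3^{-6}|\Gamma|$.

Different choices give different points $z$. Indeed, $i$ is the only index such that $\operatorname{End}_O(A_z)$ is maximal at $\nu_i$. For $j\neq i$, the $\nu_j$-adic Tate lattice of $A_z$ generates $\nu_j^{-1}T_{\nu_j}(A_y)$ over $R$. So an isomorphism between two of these points gives an element of $E^\times$ that preserves all Tate lattices of $A_y$ and is a unit at $p$. It is an automorphism of $A_y$ preserving the polarization and level structure, hence equals $1$.

For each of the $d$ points $P$ over $z$, let $H$ be the kernel of the complementary isogeny $A_z\to A_y$. Let $H'$ be the kernel of its composite with $\gamma_i$. ∎

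### 3.3. A big line bundle

On the threefold $X'^*\times\bar C$, define
$$u_H(x,c')=\langle w(\pi_Hx),\xi(c')\rangle,\qquad \Phi=[1:(u_H)_{H\in\Gamma}].$$
On the normalized graph of $\Phi$ we have three nef classes: $\mathcal L=\Phi^*\mathcal O(1)$, the class $\omega$ from $X'^*$, and the class $\mathcal F$ of a fibre over $\bar C$.

**Lemma 3.3.** *Given $M>0$, the class $\mathcal L+\mathcal F-M\omega$ is big if $m$ is large enough.*

*Proof.* We first bound $\mathcal L^2\mathcal F$ from below, using the fibre over $c$. There $u_H=\pi_H^*(b\,\partial f/f)$, where $\partial$ is the constant vector field $\xi(c)$. By Lemma 3.1, $b\,\partial f$ is a unit at $y$.

Take $P,H,H'$ as in Lemma 3.2. Put $f_1=\pi_H^*f$ and $f_2=\pi_{H'}^*f$, and complete $f_1$ to local coordinates $(t,f_1)$. Let $v_P$ be the monomial valuation with $v_P(t)=1$ and $v_P(f_1)=\mu$. By (4), $v_P(f_2)=\mu$ and $f_2/f_1$ has nonconstant residue. So $u_H$ and $u_{H'}$ have valuation $-\mu$, and their ratio has nonconstant residue.

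A regular derivation lowers $v_P$ by at most $\mu$. So every coordinate of $\Phi$ has valuation at least $-\mu$.

Take a smooth projective model of $X'\times\{c\}$ on which $\Phi$ is a morphism and each $v_P$ is a curve $E_P$. The pullback of the first coordinate hyperplane is effective and contains $E_P$ with multiplicity $\mu$. Also $\Phi|_{E_P}$ is nonconstant, so $\mathcal L\cdot E_P\ge1$. Since $\mathcal L$ is nef,
$$(\mathcal L+\mathcal F)^3\ge3\mathcal L^2\mathcal F\ge3^{-5}\mu\, d|\Gamma|.$$

Next, write the coordinates of $w$ as ratios of sections of $\omega^a$ with a common denominator. Take $a$ at least the degree of the polar divisor of $\xi$. This $a$ is independent of $m$. Clearing denominators shows that $a|\Gamma|\omega+a\mathcal F-\mathcal L$ is numerically equivalent to an effective divisor. By nefness and $\omega^3=\mathcal F^2=0$,
$$(\mathcal L+\mathcal F)^2\omega\le 2a(a+1)\,d|\Gamma|\,(\omega^2)_{X^*}.$$

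Siu's criterion says that for nef classes on a threefold, $\mathcal N_1-\mathcal N_2$ is big if $\mathcal N_1^3>3\mathcal N_1^2\mathcal N_2$ ([La, Theorem 2.2.15]; it holds in every characteristic). It applies once $\mu$ is large. ∎

### 3.4. Conclusion

By bigness, there is a proper closed $Z\subset X'\times C$ such that $(\mathcal L+\mathcal F)\cdot \bar Y\ge M\,\omega\cdot \bar Y$ for every curve $Y$ not mapping into $Z$. Enlarge $Z$ to contain the zeros of all $\pi_H^*f$.

By (F4), the images of the translates of $C$ are dense in $X\times C$. Choose one that is not contained in the image of $Z$, and lift it to $(j,\rho):Y\to X'\times C$. Every $\pi_Hj$ is a translate of $C$, so it misses $D$. By (2),
$$u_H|_Y\cdot\rho^*\tau=(\pi_Hj)^*(b\,df/f).$$

This form is regular on $Y$, because $b$ vanishes wherever $f$ does on this curve. At $\partial Y$, its poles are bounded by $\partial Y+e\operatorname{div}(j^*\mathrm{Ha})$, independently of $H$. The poles of $\rho^*\tau$ are bounded by the pullback of the polar divisor of $\tau$, whose degree we call $e'$. Hence
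$$\mathcal L\cdot\bar Y\le\chi(Y)+e(p-1)h(Y)+e'\deg\rho.$$
Dividing by $\deg\rho$ and using (2) gives
$$M\,h(C)\le 1+\chi(C)+e(p-1)h(C)+e'.$$
Since $M$ is arbitrary and $h(C)>0$, this is a contradiction. Theorem A follows. ∎

## 4. A height inequality on Siegel varieties

From now on we are in the Siegel case, with $p$ odd and $g\ge2$. Let $D\subset S$ be a locally closed divisor, with closure $\bar D$ in $S$.

**Proposition 4.1.** *There are an Igusa cover $X'$ of higher prime-to-$p$ level and a constant $c$ with the following property. If $Y$ is a separable curve in $X'$ and no point of $Y$ is isogenous to a point of $D$, then $h(Y)\le c\,\chi(Y)$.*

### 4.1. Curves avoiding finitely many translates of $\bar D$

Fix a prime $\ell\nmid pN$. By (F4), the $\ell$-power Hecke translates of $\bar D$ include infinitely many prime divisors.

The group $\operatorname{Cl}(S)$ has finite rank. To see this, pass to a smooth projective alteration of a compactification, where $\operatorname{Pic}^0(k)$ is torsion and the Néron–Severi group is finitely generated.

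So some nonconstant $f\in k(S)$ has divisor supported on these translates. Extracting $p$-th roots, we may assume $df\ne0$. Regard $w=df/f$ as a rational map $X\dashrightarrow\mathfrak t^\vee$.

For every nonzero $\xi\in\mathfrak t$, the function $\langle w,\xi\rangle$ is nonconstant. Indeed, $w$ is $\mathrm{GL}_g(\mathbb F_p)$-equivariant, so the $\xi$ giving constant functions form a subrepresentation. Since $p$ is odd, $\mathfrak t$ is irreducible. If this subrepresentation were $\mathfrak t$, then $w$ would be a nonzero invariant vector of $\mathfrak t^\vee$, which is impossible.

Let $X_\infty$ be the limit of the Igusa covers of levels $N\ell^r$. The group $G=\mathrm{Sp}_{2g}(\mathbb Q_\ell)$ acts on it and preserves $\theta$.

**Lemma 4.2.** *The $G$-translates of a nonconstant $u\in k(X)$ generate a field $L_0$ of transcendence degree $\dim X$.*

*Proof.* By (F4), $G$ does not fix $u$. So the kernel of its action on $L_0$ is a proper normal subgroup, and lies in $\{\pm1\}$.

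Let $L=k(X_\infty)$, and let $G_0$ be the principal congruence subgroup of level $\ell^2$. It acts faithfully on $L_0$, so $L=L_0L^{G_0}$ by Galois theory. Thus $\bar L_0L$ is finitely generated over $\bar L_0$, and all $\ell$-power torsion of the universal abelian variety $A$ is rational over it.

By the Lang–Néron theorem, the group of rational points is finitely generated modulo the points of the $\bar L_0$-trace. So the trace accounts for all $\ell$-power torsion, and is isogenous to $A$. By Lemma 2.2, the generic moduli point is defined over $\bar L_0$. ∎

**Lemma 4.3.** *There are a finite level $X'$, a finite union $\Delta\subset X'$ of Hecke translates of $\bar D$, and a constant $c>0$ such that $h(Y)\le c\chi(Y)$ for every separable curve $Y\to X'\setminus\Delta$.*

*Proof.* For finite $\Gamma\subset G$, consider the map on $X_\infty\times\mathbb P(\mathfrak t)$ given by
$$\Phi_\Gamma(x,[\xi])=[\xi:(\langle w(\gamma x),\xi\rangle)_{\gamma\in\Gamma}].$$
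It factors through a finite level. Let $U_\Gamma$ be the open set where all $\gamma^*f$ are units and $\Phi_\Gamma$ is quasi-finite at that level.

The fibres of $\Phi_\Gamma$ lie in slices $X_\infty\times\{[\xi]\}$. So by Lemma 4.2, every slice meets some $U_\Gamma$. Given a $k$-point $(x,[\xi])$, (F4) then provides $\gamma$ with $(\gamma x,[\xi])\in U_\Gamma$, that is, $(x,[\xi])\in U_{\Gamma\gamma}$.

The $U_\Gamma$ therefore cover all closed points of a quasi-compact scheme, so finitely many cover it. Let $X'$ be a common finite level for these. Let $\Delta$ be the union of the supports of the divisors of the $\gamma^*f$ involved.

A separable curve $Y\to X'\setminus\Delta$ lifts to $X'\times\mathbb P(\mathfrak t)$ by its tangent direction. Its generic point lands in one of the chosen $U_\Gamma$, and
$$\Phi_\Gamma|_Y=[\,j^*\theta:(j^*d\log\gamma^*f)_\gamma\,].$$
By (1), all these coordinates are sections of $\Omega^1_{\bar Y}(\partial Y)$. So $\deg_{\bar Y}\Phi_\Gamma^*\mathcal O(1)\le\chi(Y)$.

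Finally, $h(Y)\le c\deg_{\bar Y}\Phi_\Gamma^*\mathcal O(1)$ for curves generically in $U_\Gamma$. Indeed, take any irreducible closed subset of $U_\Gamma$. By quasi-finiteness, $\Phi_\Gamma^*\mathcal O(1)$ is big on the closure of the graph over it. So $c\,\Phi_\Gamma^*\mathcal O(1)-\omega$ is effective there for some $c$. This proves the bound off a proper closed subset, and Noetherian induction finishes the proof. ∎

### 4.2. Sets of codimension two are negligible

It remains to handle $\bar D\setminus D$. Let $N'$ be the level of $X'$, and choose a prime $\ell'\equiv1\bmod pN'$.

Quotienting by Lagrangian subgroups of $A[\ell']$ defines a finite étale admissible correspondence on $X'$, of some degree $b$. It is symmetric, by passage to the complementary isogeny. Its iterates have dense orbits by (F4).

Let $\mathsf P$ be the associated averaging operator on real constructible functions on $X'(k)$. It does not increase the dimension of supports. Degrees of subvarieties are taken with respect to $\omega$ on $X'^*$.

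**Lemma 4.4.** *Let $d_0<\dim X'$. Let $\lambda$ be a positive $\mathsf P$-invariant linear functional on the constructible functions with support of dimension at most $d_0$. Suppose $\lambda(1_Z)\le c_0(\deg Z)^{1/2}$ for all closed equidimensional $Z$ of dimension at most $d_0$. Then $\lambda=0$.*

*Proof.* Assume inductively that $\lambda$ kills functions with support of dimension less than $d$. On functions with support of dimension at most $d$, it then depends only on the generic values on the set $\mathcal Z$ of $d$-dimensional irreducible closed subsets.

On $\mathcal Z$, the operator $\mathsf P$ is a stochastic matrix $\mathsf P(Z,Z')$. The number $b\deg Z\cdot\mathsf P(Z,Z')$ is the total degree of the $d$-dimensional components of the part of the correspondence over $Z\times Z'$. It is therefore symmetric in $Z$ and $Z'$. So $\mathsf P$ is a self-adjoint contraction of $\ell^2(\mathcal Z,\deg)$, and it preserves $\sum\varphi(Z)\deg Z$.

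A nonzero fixed vector would, after a change of sign, attain a positive maximum on a finite subset of $\mathcal Z$. The union of that subset would be stable under the correspondence, contradicting (F4).

Fix $Z\in\mathcal Z$. By the mean ergodic theorem, $\varphi_m=\frac1m\sum_{i<m}\mathsf P^i1_Z$ tends to zero in $\ell^2$. In particular $\epsilon_m=\max_{\mathcal Z}\varphi_m\to0$. The union $Z_t$ of those $Z'$ with $\varphi_m(Z')\ge t$ has degree at most $(\deg Z)/t$. Hence
$$\lambda(1_Z)=\lambda(\varphi_m)=\int_0^{\epsilon_m}\lambda(1_{Z_t})\,dt\le2c_0(\epsilon_m\deg Z)^{1/2}\longrightarrow0.\qquad∎$$

**Lemma 4.5.** *Let $\Sigma\subset X'$ be closed of codimension at least two, let $Y$ be a curve in $X'$, and let $\epsilon>0$. Then some translate $(Y',j',\rho)$ satisfies $\#j'^{-1}(\Sigma)\le\epsilon\deg\rho$.*

*Proof.* For constructible $\varphi$, let $J(\varphi)$ be its generic value on $Y$. Put
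$$I(\varphi)=\sum_{y\in Y(k)}\bigl(\varphi(jy)-J(\varphi)\bigr),$$
a finite sum. The $m$-th iterate of the correspondence produces translates $Y'$ of total degree $b^m$. For closed $Z$, the number $J(\mathsf P^m1_Z)$ is the proportion of them, weighted by degree, that map into $Z$. Also
$$I(\mathsf P^m1_Z)=b^{-m}\sum_{j'(Y')\not\subset Z}\#j'^{-1}(Z)\le e\,h(Y)\tag{5}$$
whenever $Z$ is cut out by sections of $\omega^e$ on $X'^*$.

So both sequences are bounded, for every $\varphi$. Fix a Banach limit and define the $\mathsf P$-invariant functionals
$$\lambda_0(\varphi)=\operatorname{LIM}J(\mathsf P^m\varphi),\qquad\lambda_1(\varphi)=\operatorname{LIM}I(\mathsf P^m\varphi).$$
Since $\lambda_0(1_Z)\le1$, Lemma 4.4 shows that $\lambda_0$ kills all functions with nondense support.

Suppose $\varphi\ge0$ is supported in a proper closed set $Z$. Translates not in $Z$ contribute nonnegatively to $I(\mathsf P^m\varphi)$. Each of the others contributes at least $-c_\varphi b^{-m}h(Y')$, as one sees by writing $\varphi$ as a combination of indicators of closed sets. Thus $\lambda_1(\varphi)\ge-c_\varphi h(Y)\lambda_0(1_Z)=0$. So $\lambda_1$ is positive on functions with nondense support.

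Let $Z$ have pure dimension $d\le\dim X'-2$. In a fixed projective embedding by a power of $\omega$, its Hilbert function in degree $e$ is $O(e^d\deg Z)$, uniformly in $Z$ [Cha]. Comparing with the Hilbert function of $X'^*$, we find a nonzero section of some $\omega^e$ vanishing on $Z$, with $e=O((\deg Z)^{1/2})$. By positivity and (5), $\lambda_1(1_Z)=O((\deg Z)^{1/2})$.

Lemma 4.4 now gives $\lambda_1(1_\Sigma)=0$. So the nonnegative sequence $I(\mathsf P^m1_\Sigma)+J(\mathsf P^m1_\Sigma)$ takes arbitrarily small values. Averaging over the translates not contained in $\Sigma$ gives the result. ∎

*Proof of Proposition 4.1.* Take $X',\Delta,c$ from Lemma 4.3. Hecke correspondences are finite. So outside a closed set $\Sigma$ of codimension at least two in $X'$, every point of $\Delta$ is isogenous to a point of $D$.

Translates of $Y$ therefore meet $\Delta$ only in $\Sigma$. Take $Y'$ from Lemma 4.5 and apply Lemma 4.3 to $Y'\setminus j'^{-1}(\Sigma)$. By (2), $h(Y)\le c(\chi(Y)+\epsilon)$. Let $\epsilon\to0$. ∎

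## 5. Isogenous curves of large height

**Proposition 5.1.** *Let $C$ be a separable curve in $X'$. There are separable curves $Y_n$ in $X'$, finite étale of degree $d_n$ over $C$, whose families are isogenous to the pullback of the family on $C$, such that*
$$h(Y_n)\ge c_1p^{2n}d_n,\qquad\chi(Y_n)\le c_2p^nd_n.$$
*The constants $c_1,c_2>0$ are independent of $n$.*

**Proof of Theorem B from Proposition 5.1.** Suppose the theorem fails. After lifting to level $N$ and applying Lemma 2.1, no point of $C$ is isogenous to a point of $D$. Lift the smooth ordinary locus of $C$ to $X'$. Proposition 4.1 applies to every $Y_n$ and gives $c_1p^{2n}\le cc_2p^n$. This is false for large $n$. ∎

### 5.1. A local invariant

Let $(\mathbb K,v)$ be a complete algebraically closed valued field of characteristic $p$, with valuation ring $R$. For a principally polarized ordinary $A/\mathbb K$, let $\delta(A)$ be the valuation of the Hasse invariant of its semiabelian model. Write $T(A)^\vee=\operatorname{Hom}(T(A),\mathbb Z_p)$.

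The next lemma uses logarithmic growth of unit-root vectors, as studied for example in [KM]. The form $\kappa$ is an elementary substitute for an extension class on the Fargues–Fontaine curve.

**Lemma 5.2.** *There is a normed $\mathbb Q_p$-vector space $Q$ and, for each such $A$, a symmetric bilinear form $\kappa_A$ on $T(A)^\vee[1/p]$ with values in $Q$, such that:*

1. *$\kappa_A$ is compatible with polarization-preserving quasi-isogenies;*
2. *$\|\kappa_A(\phi,\phi')\|\le8\delta(A)$ for $\phi,\phi'\in T(A)^\vee$;*
3. *$\kappa_A\ne0$ if $\delta(A)>0$.*

*Proof.* Let $B$ be the abelian part of the Raynaud extension of $A$ [FC, Ch. II–III]. It is principally polarized, has good reduction, and is functorial in $A$. Moreover $\delta(B)=\delta(A)$, and $T(B)$ is a saturated submodule of $T(A)$. Defining $\kappa_A$ by restricting functionals to $T(B)$, we reduce to the case of good reduction. Put $\delta=\delta(A)$.

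*The space $Q$.* Let $W=W(\mathbb K)$, with Frobenius $\sigma$. For $x=\sum p^i[x_i]$ put
$$w_n(x)=\max(0,-v(x_0),\dots,-v(x_n)),\qquad\|x\|=\limsup_n p^{-n}w_n(x).$$
For nonzero $t\in R$, we have $w_n(x)\le v(t)$ exactly when $[t]x\in W(R)+p^{n+1}W$. It follows that
$$w_n(x+y)\le\max(w_n(x),w_n(y)),\qquad w_n(xy)\le w_n(x)+w_n(y).$$
Also $w_n(\sigma x)=p\,w_n(x)$ and $w_{n+1}(px)=w_n(x)$, so $\|px\|=\|x\|/p$.

Thus $W^0=\{\|x\|=0\}$ is a ring containing $W(R)$, and
$$Q=\{\|x\|<\infty\}[1/p]\,\big/\,W^0[1/p]$$
is a normed $\mathbb Q_p$-space. If $a\in W(R)$ has $a_0\neq0$, the geometric series gives $w_n(a^{-1})\le(n+1)v(a_0)$. In particular $a^{-1}\in W^0$.

*Growth estimates.* Let $M=H^1_{\rm cris}(A/W(R))$, with its operators $\mathsf F,\mathsf V$ and its perfect alternating pairing. Extend $w_n$ and $\|\cdot\|$ to $M_W=M\otimes W$ by taking maxima of coordinates. By ordinarity,
$$M_W=(L_0\oplus L_1)\otimes W,\qquad L_0=M_W^{\mathsf F=1}=T(A)^\vee,\qquad L_1=M_W^{\mathsf V=1}.$$
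The lattices $L_0$ and $L_1$ are isotropic and dual to each other.

Since $\mathsf V$ is $\sigma^{-1}$-linear and preserves $M$, we have $w_n(\mathsf Vx)\le w_n(x)/p$. Hence $L_1\subset M$. For $y\in L_0$ we have $\mathsf Vy=py$, so $w_{n+1}(y)\ge p\,w_n(y)$. Thus $\|y\|=0$ only if $y\in M$. If $L_0\subset M$, duality gives $M=(L_0\oplus L_1)\otimes W(R)$, and the special fibre is ordinary. Therefore
$$\delta>0\ \Longrightarrow\ \|y\|>0\text{ for some }y\in L_0.\tag{6}$$

For an upper bound, choose a basis adapted to the Hodge filtration. The equation $\mathsf Fy=y$ for $y=(y',y'')$ reads
$$y'=a\,\sigma y'+pb\,\sigma y'',\qquad y''=c\,\sigma y'+pd\,\sigma y''.$$
Here $a,b,c,d$ are matrices over $W(R)$, and $a$ lifts the Hasse–Witt matrix. So $w_n(a^{-1})\le(n+1)\delta$.

Put $\alpha=w_n(y')$ and $\beta=p\,w_{n-1}(y)$, with $w_{-1}=0$. The first equation gives $p\alpha\le(n+1)\delta+\max(\alpha,\beta)$, whence $p\alpha\le2(n+1)\delta+\beta$. The second then gives
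$$w_n(y)\le2(n+1)\delta+p\,w_{n-1}(y).$$
Summing,
$$\|y\|\le2\delta\sum_{n\ge0}(n+1)p^{-n}\le8\delta.\tag{7}$$

*The form.* Choose dual bases $y_i$ of $L_0$ and $x_i$ of $L_1$. The matrix of the functionals $\langle\,\cdot\,,x_i\rangle$ on $M$ has entries in $W(R)$. One of its maximal minors is nonzero mod $p$, hence invertible in $W^0$. So for each $y\in L_0$ there is $z\in M\otimes W^0$ with $y-z\in L_1\otimes W$. Define
$$\kappa(y,\tilde y)=\langle z,\tilde y\rangle\in Q.$$

Let $\tilde z$ be chosen likewise for $\tilde y$. Expanding $\langle y-z,\tilde y-\tilde z\rangle=0$ gives $\langle z,\tilde y\rangle\equiv\langle\tilde z,y\rangle\bmod W^0$. So $\kappa$ is independent of the choices, symmetric and bilinear.

The construction works in the same way after inverting $p$, which proves the first assertion. The second follows from (7). Finally, $y=z+\sum_i\langle z,y_i\rangle x_i$. So $\kappa=0$ would force $\|y\|=0$ for all $y\in L_0$, and (6) proves the third assertion. ∎

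### 5.2. Proof of Proposition 5.1

Let $K=k(C)$, let $A/K$ be the generic fibre, and put $T=T(A)$. Let $\delta_v$ be the order of the Hasse invariant at $v\in\bar C$. Since $h(C)>0$, some $v_0$ has $\delta_{v_0}>0$. Extend $v_0$ to $\bar K$, and let $\kappa\ne0$ be the form of Lemma 5.2.

Since $C$ is separable and $p$ is odd, some $e\in T$ has $\theta(e,e)|_C\ne0$. The primitive $\phi\in T^\vee$ with $\phi(e)\equiv0\bmod p$ form an open set, which is nonempty because $g\ge2$. A nonzero quadratic map cannot vanish on it. So we may choose such a $\phi$ with $\kappa(\phi,\phi)\neq0$. Adjusting $e$ modulo $pT$, assume $\phi(e)=0$.

**Construction.** Let $K_n/K$ be the Galois extension cut out by $T/p^n$. The connected part of $A[p^\infty]$ is geometrically $T^\vee\otimes\mu_{p^\infty}$. So $\phi$ defines a subgroup $G_n\cong\mu_{p^n}$ over $K_n$.

Let $H_n$ be the sum of $G_n^\perp\subset A[p^n]$ and the preimage of $G_n$ under multiplication by $p^n$ on $A[p^\infty]^0$. Over $\bar K$, in a basis adapted to $\phi$,
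$$H_n=\mu_{p^{2n}}\oplus(\mu_{p^n}\oplus\mathbb Z/p^n)^{g-1}.$$
This is Lagrangian in $A[p^{2n}]$. So $A_{n,\phi}=A/H_n$ is principally polarized, and $p^{-n}$ times the quotient map is a polarization-preserving quasi-isogeny. It identifies
$$T(A_{n,\phi})=\ker\phi+p^nT.\tag{8}$$

Galois acts trivially on this lattice modulo $p$ over $K_{n+1}$. Let $Y_n$ be the étale cover of $C$ with function field $K_{n+1}$. Then $A_{n,\phi}$ defines a map $Y_n\to X'$.

**Separability.** The vector $e$ lies in the lattice (8). By functoriality in (F3), and because $1+tk[[t]]$ is torsion-free, $q(e,e)$ is the same for $A$ and $A_{n,\phi}$. Its logarithmic derivative is nonzero, so $Y_n$ is separable.

**Height.** By (8), $p^{-n}\phi\in T(A_{n,\phi})^\vee$. Lemma 5.2 gives
$$8\,\delta(A_{n,\phi})\ge p^{2n}\|\kappa(\phi,\phi)\|.$$
Fix $r$ such that $\|\kappa(\phi',\phi')\|=\|\kappa(\phi,\phi)\|$ whenever $\phi'\equiv\phi\bmod p^r$. The same lower bound then holds for every conjugate $A_{n,\sigma\phi}$ with $\sigma$ trivial on $K_r$. Counting only the zeros of the Hasse invariant above $v_0$,
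$$(p-1)h(Y_n)\ge\sum_{\sigma\in\operatorname{Gal}(K_{n+1}/K)}\delta(A_{n,\sigma\phi})\ge\frac{d_n\,p^{2n}\|\kappa(\phi,\phi)\|}{8[K_r:K]}.$$

**Ramification.** The field $K_n$ is generated by $g$ points of the étale group scheme $\ker(V^n:A^{(p^n)}\to A)$, where $V$ is Verschiebung. Let $P$ be one of them, and let $v\in\partial C$. We claim that the different of $K_v(P)/K_v$ has valuation at most $p^n\delta_v$, with $v$ normalized on $K_v$.

Uniformize $A=\mathcal G/\Lambda$ over $K_v$. Here $\mathcal G$ is an extension of an abelian scheme $B/\mathcal O_v$ by a split torus, and $\Lambda\subset\mathcal G(K_v)$. Lift $P$ to a point $\tilde P$ of $\mathcal G^{(p^n)}$, so that $V^n\tilde P\in\Lambda$.

Verschiebung is an isomorphism on tori. So $\tilde P$ is determined by $V^n\tilde P$ together with its image in $B^{(p^n)}$. That image lies in the fibre $\operatorname{Spec}\mathcal R$ of $V^n:B^{(p^n)}\to B$ over an $\mathcal O_v$-point.

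The algebra $\mathcal R$ is finite flat, generically étale, and a local complete intersection over $\mathcal O_v$. Its trace dual is therefore generated by the inverse of the Jacobian $\det\operatorname{Lie}(V^n)$. This Jacobian has valuation
$$(1+p+\dots+p^{n-1})\delta_v\le p^n\delta_v.$$
The trace dual of the normalization of $\mathcal R$ is contained in that of $\mathcal R$. This proves the claim.

The different of a compositum divides the product of the differents. Riemann–Hurwitz now gives
$$\chi(Y_n)\le d_n\Bigl(\chi(C)+g\,p^{n+1}\sum_v\delta_v\Bigr).$$
This proves Proposition 5.1, and with it Theorem B. ∎
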